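# Gaussian measures under the Benjamin–Ono–BBM flow: a unique critical flow and the sharp transition to singularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a global flow for the periodic Benjamin–Ono–BBM equation that preserves the log-correlated Gaussian measure attached to its energy, and we prove pathwise uniqueness. This problem is critical for the probabilistic scaling. We also prove global well-posedness in BMO and in Hölder spaces, and norm inflation in $H^\sigma$ for $0\le\sigma<1/2$. We then determine how the Gaussian measures of every regularity $s\ge0$ are transported. For $0<s\le1/2$ they become singular at every nonzero time, as conjectured by Forlano. For $s>1/2$ we identify the transported density.

## 1. Introduction

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$, with normalized measure. We study real, mean-zero solutions of $u_t+|D|u_t+u_x+(u^2)_x=0$, that is,
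$$u_t=F(u):=J(u+u^2),\qquad J=-\partial_x(1+|D|)^{-1}.\tag{1}$$
The energy $E(u)=\sum_{n\ge1}(1+n)|\hat u(n)|^2$ is conserved.

Let $g_n$, $n\geq1$, be independent standard complex Gaussians, with $\mathbb E|g_n|^2=1$ and $g_{-n}=\bar g_n$. Define
$$\mu_s=\operatorname{Law}\sum_{n\ne0}\frac{g_ne^{inx}}{|n|^{s+1/2}},\qquad \gamma=\operatorname{Law}\sum_{n\ne0}\frac{g_ne^{inx}}{(1+|n|)^{1/2}}.$$
Formally $d\gamma=Z^{-1}e^{-E(u)}du$. This measure lives on the space $\mathcal H=\bigcap_{\varepsilon>0}H^{-\varepsilon}$ of real mean-zero distributions, and $\gamma(L^2)=0$.

### Previous results

Equation (1) is globally well-posed in $H^\sigma$ for $\sigma\ge1/2$ [M, ASB, HM]. This remains the best range listed in [Ba], where norm inflation is proved for $\sigma<0$. For $0\le\sigma<1/2$, failure of smoothness of the solution map was known on the line [CP].

Within the programme begun by Tzvetkov [Tz], quasi-invariance of $\mu_s$ was proved by Genovese, Lucà and Tzvetkov [GLT] for $s>1$, and by Forlano [F] for $s>1/2$. The following problems were left open in [F].

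1. Is there any well-defined dynamics on the support of $\gamma$?
2. Is (1) well-posed below $H^{1/2}$, deterministically or $\mu_s$-almost surely?
3. Is the transport of $\mu_s$ singular for $0<s\le1/2$, as conjectured there?
4. What is the transported density for $s>1/2$? This was first asked in [GLT].

The closest comparison is the cubic Szegő equation. For it, Coe and Tolomeo [CT] proved singularity outside a countable set of times, leaving open the endpoint regularity and one exceptional regularity. For the analogue of $\gamma$, compactness gives stationary solutions without uniqueness [BTT].

### New results

Let $\pi_N$ be the projection onto $|n|\le N$, and let $\Phi^N_t$ be the Galerkin flow of
$$F_N(u)=J\big(u+\pi_N[(\pi_Nu)^2]\big).$$
On the low modes, $\Phi_t^N$ is Hamiltonian and preserves $E$ and Lebesgue measure. It rotates each remaining mode. Hence it is global and preserves $\gamma$.

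For $u\in\mathcal H$, we interpret $u^2$ as the limit in $\mathcal H$ of $(\pi_Nu)^2$ minus its mean, when this limit exists. Since $J$ annihilates constants, this does not change the equation. A *solution* is a path $u\in C(I;\mathcal H)$ satisfying the integral form of (1) in each $H^{-\varepsilon}$.

In (5) we define an explicit Borel function $\mathcal N:\mathcal H\to[0,\infty]$ with $\int\mathcal N\,d\gamma<\infty$. A solution is *admissible* if $\mathcal N(u(\cdot))\in L^1_{\rm loc}(I)$.

**Theorem 1 (the critical flow).**

(a) Two admissible solutions on an interval that agree at one time coincide.

(b) There are a Borel set $\Sigma\subset\mathcal H$ with $\gamma(\Sigma)=1$ and a group $(\Phi_t)_{t\in\mathbb R}$ of $\gamma$-preserving Borel bijections of $\Sigma$ whose orbits are admissible solutions.

(c) For all $T,\varepsilon>0$,
$$\int\sup_{|t|\le T}\|\Phi^N_tu-\Phi_tu\|_{H^{-\varepsilon}}^2\,d\gamma(u)\le C_{T,\varepsilon}\,e^{-c_T\sqrt{\log N}},\qquad c_T>0 .$$
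In particular, the convergence is almost sure along dyadic $N$.

(d) Every random solution whose one-time laws are bounded by $C\gamma$ satisfies $u(t)=\Phi_t(u(0))$ for all $t$, almost surely.

**Theorem 2 (deterministic theory).**

(a) Each $u_0\in BMO$ has a unique solution in $C(\mathbb R;L^2)\cap L^\infty_{\rm loc}(\mathbb R;BMO)$. It satisfies
$$\|u(t)\|_{BMO}\le\exp\big(C(1+\|u_0\|_{BMO})^2(1+|t|)^2\big).\tag{2}$$
The flow $\Phi_t$ is Lipschitz for the $L^2$ distance on bounded sets of $BMO$.

(b) For $0<\alpha<1$, $\Phi_t$ is a real-analytic map of $C^\alpha$, Lipschitz on bounded sets, locally uniformly in $t$. In particular, (1) is $\mu_s$-almost surely globally well-posed for every $s>0$.

(c) For $0\le\sigma<1/2$, there are smooth solutions $u_k$ and times $t_k\to0$ with $\|u_k(0)\|_{H^\sigma}\to0$ and $\|u_k(t_k)\|_{H^\sigma}\to\infty$.

**Theorem 3 (classification).** Let $t\ne0$.

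(a) The measure $(\Phi_t)_\#\mu_0$ is equivalent to $\mu_0$.

(b) If $0<s\le1/2$, then $(\Phi_t)_\#\mu_s\perp\mu_s$.

(c) If $s>1/2$, then
$$\frac{d(\Phi_t)_\#\mu_s}{d\mu_s}(u)=\exp\int_0^tQ(\Phi_{-\tau}u)\,d\tau,$$
where $Q$ is the $L^2(\mu_s)$-limit of the cubic polynomials (17).

### The critical difficulty

Under $\mu_s$, a dyadic block at frequency $N$ has size $N^{-s}$, and its self-interaction has size $N^{-2s}$. The dispersion relation is bounded, so time integration gains nothing. Thus $s=0$ is critical in the sense of Deng, Nahmod and Yue [DNY]. In fact $F(u)$ is logarithmically rougher than $u$ there.

We compare two solutions in $H^{-1/(2K)}$ and let $K\to\infty$. Interactions that descend by more than $K$ octaves are exponentially small in $K$, by invariance. Low–high interactions are almost skew-adjoint. The remaining interactions have Lipschitz constant $O(K)$, up to an exponentially small error. This is exactly the balance needed for an argument of Yudovich's type.

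Bourgain and Bulut [BB] used invariance and a logarithmic Gronwall argument to compare Galerkin flows in a different critical problem; see also [BCST].

We do not claim uniqueness outside the admissible class, or convergence at $s=0$ of exact solutions with mollified data.

### Notation

Fix a smooth even $\varphi$, equal to $1$ on $[-1,1]$, nonincreasing on $[1,2]$ and zero outside $(-2,2)$. Let $S_j$ have symbol $\varphi(2^{-j}n)$. Put $\Delta_j=S_j-S_{j-1}$, whose spectrum lies in $2^{j-1}<|n|<2^{j+1}$. Thus $\Delta_j=0$ for $j<0$.

We use standard Gaussian tools from [Bo]: Wick's formula, the Poincaré and isoperimetric inequalities, and Kakutani's theorem. Other notation is local to each section.

## 2. Proof of Theorem 1

In this section $\mathbb E$ is integration against $\gamma$, $f_j=\Delta_jf$, and $K\ge10$ is an integer. Implicit constants are independent of $j,K,N$. Set
$$\langle f,g\rangle_K=\sum_{j\ge0}2^{-j/K}\langle f_j,g_j\rangle_{L^2}.$$
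The norm $\|\cdot\|_K$ increases with $K$. On mean-zero distributions it is equivalent to the $H^{-1/(2K)}$ norm, uniformly in $K$.

### 2.1. Gaussian estimates

For $n\ne0$ and $|\theta_m|\le1$, Wick's formula gives
$$\mathbb E\Big|\sum_m\theta_m\hat u(m)\hat u(n-m)\Big|^2\lesssim\sum_m\frac{|\theta_m|^2}{(1+|m|)(1+|n-m|)}\lesssim\frac{\log(2+|n|)}{|n|}.$$
The bound improves to $C/L$ if $L\ge2|n|$ and $\theta_m=0$ whenever $|m|,|n-m|\le L$.

The mean-zero parts of $(\pi_Nu)^2$ form a martingale, which is therefore bounded in $L^2(\gamma;H^{-\varepsilon})$ for every $\varepsilon>0$. So $u^2$ and $F(u)$ are defined almost surely. The improved bound gives
$$R_{j,K}(u):=\Delta_j\big(u^2-(S_{j+K}u)^2\big),\qquad \mathbb E\|R_{j,K}\|_2^2\lesssim2^{-K}.\tag{3}$$
The two bounds also give $\mathbb E\|\Delta_j(F_N-F)\|_2^2\lesssim(1+j)\min(1,2^j/N)$. Bounding the minimum by $(2^j/N)^{1/(2K)}$ and summing, we get
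$$\mathbb E\|F_N-F\|_K^2\lesssim K^2N^{-1/(2K)}.\tag{4}$$

Write $J\Delta_j^2f(x)=\int_{\mathbb R}k_j(y)f(x-y)\,dy$. The kernel $k_j$ is real and odd, and $|k_j(y)|\lesssim2^j(1+2^j|y|)^{-4}$. Define the functions of $x$
$$G_j(u)=\int_{\mathbb R}|k_j(y)|\,|S_{j-4}u(x-y)-S_{j-4}u(x)|\,dy,$$
$$Z_{j,K}(u)=G_j(u)+\sum_{a=j-3}^{j+K}u_a^2,\qquad W_{j,K}(u)=(S_{j+5}u)^2+\sum_{b=j-2}^{j+K}u_b^2.$$

Fix $x$. The variables $u_a(x)$ are centered Gaussians of bounded variance. Those with even $a$ are independent, as are those with odd $a$. The increment in $G_j$ has variance $O(4^jy^2)$, so $\|G_j(x)\|_{L^p(\gamma)}\lesssim\sqrt p$ by Minkowski's inequality. Hölder's inequality now gives absolute constants $c,C_1>0$ such that
$$\mathbb E\,e^{cZ_{j,K}(x)}\le e^{C_1K}.$$
Put $\Lambda=(C_1+\log4)/c$ and $X_{j,K}=(Z_{j,K}-\Lambda K)_+$. Then $\mathbb E\|X_{j,K}\|_2^2\lesssim4^{-K}$. Since $S_{j+5}u(x)$ has variance $O(1+j)$, we also have $\mathbb E\|W_{j,K}\|_2^2\lesssim(j+K)^2$.

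Define
$$\mathcal N(u)=\sum_{K\ge10}2^{K/2}\sum_{j\ge0}2^{-j/K}\Big(2^K\|X_{j,K}(u)\|_2^2+2^{-K}\|W_{j,K}(u)\|_2^2+\|R_{j,K}(u)\|_2^2\Big),\tag{5}$$
with $\mathcal N(u)=\infty$ when $u^2$ is undefined. The estimates above give
$$\mathbb E\,\mathcal N\lesssim\sum_KK^32^{-K/2}<\infty.$$

### 2.2. The key inequality

**Proposition 4.** There is an absolute constant $C_0$ such that, for all $K\ge10$ and all $u,v$ with $\mathcal N(u),\mathcal N(v)<\infty$,
$$|\langle F(u)-F(v),u-v\rangle_K|\le C_0K\|u-v\|_K^2+C_02^{-K/2}\big(\mathcal N(u)+\mathcal N(v)\big).$$

*Proof.* Let $w=u-v$ and $z=u+v$. Fix $j$ and omit the subscripts $j,K$ from $R,Z,W,X$. We have
$$\Delta_j(u^2-v^2)=\Delta_j(S_{j+K}z\cdot S_{j+K}w)+R(u)-R(v).$$
Put $\zeta=S_{j-4}z$ and $\tilde w=\sum_{|b-j|\le2}w_b$. By the Fourier supports, the first term on the right equals $\Delta_j(\zeta\tilde w+B)$, where
$$B=\sum_{a=j-3}^{j+3}z_a\,S_{j+5}w+\sum_{a=j+4}^{j+K}z_a\sum_{\substack{|b-a|\le2\\ b\le j+K}}w_b.$$
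Cauchy–Schwarz in $a$ gives the pointwise bound $B^2\lesssim Z(z)W(w)$.

Since $\Delta_j\tilde w=w_j$ and $k_j$ is odd,
$$\langle J\Delta_j(\zeta\tilde w),w_j\rangle=\frac12\iint k_j(y)\big(\zeta(x-y)-\zeta(x)\big)\tilde w(x-y)\tilde w(x)\,dy\,dx.$$
By $2|ab|\le a^2+b^2$ and symmetry, its modulus is at most $\int G_j(z)\tilde w^2$.

The linear term $\langle Jw_j,w_j\rangle$ vanishes. Therefore
$$|\langle\Delta_j(F(u)-F(v)),w_j\rangle|\lesssim\int Z(z)\tilde w^2+K\|w_j\|_2^2+\frac1K\int Z(z)W(w)+\|R(u)\|_2^2+\|R(v)\|_2^2.$$
We use three pointwise bounds:
$$Z(z)\le4\Lambda K+2X(u)+2X(v),\qquad \tilde w^2\le5W(w),\qquad W(w)\le2W(u)+2W(v).$$
Together with $ab\le2^Ka^2+2^{-K}b^2$, they bound the right side by a constant times
$$K\sum_{|b-j|\le2}\|w_b\|_2^2+\int W(w)+\sum_{f=u,v}\Big(2^K\|X(f)\|_2^2+2^{-K}\|W(f)\|_2^2+\|R(f)\|_2^2\Big).$$

Multiply by $2^{-j/K}$ and sum in $j$. The first term contributes $O(K\|w\|_K^2)$. So does the second, because almost orthogonality gives $\int W(w)\lesssim\sum_{b\le j+K}\|w_b\|_2^2$, while
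$$\sum_{j\ge b-K}2^{-j/K}\lesssim K2^{-b/K}.$$
By (5), the last term contributes at most $2^{-K/2}(\mathcal N(u)+\mathcal N(v))$. ∎

### 2.3. Stability and uniqueness

Suppose that $u_t=F(u)+f$ and $v_t=F(v)+g$ on $[0,T]$, with $u(0)=v(0)$. Define $\tau>0$ by $e^{(2C_0+1)\tau}=2^{1/4}$. Let $m=\lceil T/\tau\rceil$ and $L=2^mK$, and put
$$b(t)=2C_0\big(\mathcal N(u(t))+\mathcal N(v(t))\big)+2^{L/2}\|f(t)-g(t)\|_L^2,\qquad \mathcal B=\int_0^Tb\,dt.$$
We claim that
$$\sup_{[0,T]}\|u-v\|_K^2\le m\mathcal B\,2^{-K/2}.\tag{6}$$

We may assume $\mathcal B<\infty$. For $10\le k\le L$, Proposition 4 shows that $w=u-v$ satisfies
$$\frac d{dt}\|w\|_k^2\le(2C_0+1)k\|w\|_k^2+2^{-k/2}b(t)\quad\text{a.e.}$$
Let $k=2^{m-i}K$ with $0\le i<m$, and suppose $\|w\|_k^2\le i\mathcal B2^{-k/2}$ up to time $i\tau$. This holds for $i=0$. Up to time $\min((i+1)\tau,T)$, Gronwall's inequality gives
$$\|w\|_{k/2}^2\le\|w\|_k^2\le2^{k/4}(i+1)\mathcal B\,2^{-k/2}=(i+1)\mathcal B\,2^{-k/4}.$$
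This is the hypothesis for $i+1$, so (6) follows by induction. The same proof works backward in time.

For two admissible solutions we have $f=g=0$, so $\mathcal B$ is finite and independent of $K$. Letting $K\to\infty$ in (6) proves (a).

### 2.4. Construction of the flow

Apply (6) to the Galerkin solutions $u^N$ and $u^{N'}$, $N'\ge N$, with a common initial value of law $\gamma$. Here $f=(F_N-F)(u^N)$ and $g=(F_{N'}-F)(u^{N'})$. Both solutions have law $\gamma$ at every time, so (4) gives
$$\mathbb E\,\mathcal B\lesssim T\big(1+2^{L/2}L^2N^{-1/(2L)}\big).$$
For large $N$, choose the largest $K$ for which $L^2\le\frac12\log_2N$. Then $\mathbb E\mathcal B\lesssim T$, and
$$\mathbb E\sup_{|t|\le T}\|u^N-u^{N'}\|_{H^{-\varepsilon}}^2\le C_{T,\varepsilon}e^{-c_T\sqrt{\log N}}.$$
Thus $u^N$ converges at this rate, and almost surely along dyadic $N$, to some $u\in C(\mathbb R;\mathcal H)$. Each $u(t)$ has law $\gamma$.

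To pass to the limit in the equation, write
$$F_N(u^N)-F(u)=(F_N-F_M)(u^N)+\big(F_M(u^N)-F_M(u)\big)+(F_M-F)(u).$$
By (4), the outer terms are small in $L^2(\gamma;H^{-\varepsilon})$ when $M$ and $N$ are large, uniformly in $t$. For fixed $M$, the middle term tends to zero in probability and is uniformly bounded in that space. Hence $F_N(u^N)\to F(u)$ in $L^1(dt\,d\gamma;H^{-\varepsilon})$ on bounded time intervals, and $u$ is almost surely a solution. It is admissible by Fubini's theorem, since $\mathbb E\mathcal N<\infty$.

The global admissible solutions form a Borel subset of the Polish space $C(\mathbb R;\mathcal H)$, invariant under time translation. Evaluation at $t=0$ is injective on this subset, by (a). By the Lusin–Souslin theorem, its image $\Sigma$ is Borel and its inverse is Borel. Time translation therefore defines the group $\Phi_t$ on $\Sigma$. This proves (b) and (c).

A random solution as in (d) is almost surely admissible, again by Fubini's theorem. So (d) follows from (a). ∎

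The ratios of the variances of $\mu_0$ and $\gamma$ are $1+1/|n|$. The two measures are thus equivalent by Kakutani's theorem, which proves **Theorem 3(a)**.

## 3. Proof of Theorem 2

At high frequency, (1) is a perturbation of a quadratic Szegő equation. The Hankel identity and the $L^2$ estimate below are adapted from Thirouin [Th], following Gérard–Grellier [GG] and Gérard–Koch [GK]. The new point is to control the perturbation, which is itself quadratic, for all time.

For real mean-zero $u$, let $\Gamma_u=(\hat u(j+k+1))_{j,k\ge0}$ act on $\ell^2$. The theorems of Nehari and Fefferman give $\|\Gamma_u\|\simeq\|u\|_{BMO}$ [P]. We also use $H^{1/2}\subset BMO\subset L^p$ for $p<\infty$.

### 3.1. The a priori bound

The space $C^\alpha$ is an algebra and $J$ is bounded on it. So (1) is a polynomial ODE in $C^\alpha$, with an analytic local flow. Let $u$ be such a local solution. For $n\ge1$,
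$$\partial_t\hat u(n)=-i\,\widehat{(u+u^2)}(n)+r_n,\qquad r_n=\frac{i\,\widehat{(u+u^2)}(n)}{1+n}=-\frac{\partial_t\hat u(n)}n.\tag{7}$$
Let $H=\frac12I+(\hat u(j-k))_{j,k\ge0}$, which is bounded and self-adjoint. Split the sum
$$\widehat{u^2}(j+k+1)=\sum_{l\in\mathbb Z}\hat u(j-l)\hat u(l+k+1)$$
into $l\ge0$ and $l<0$. This gives
$$\partial_t\Gamma_u=-i(H\Gamma_u+\Gamma_uH^{\top})+\mathcal R,\qquad \mathcal R=(r_{j+k+1})_{j,k\ge0}.$$
The operator $\mathcal R$ is Hilbert–Schmidt, and is continuous in $t$ for that norm.

Let $U$ be the unitary solution of $U'=-iHU$, $U(0)=I$. Put
$$A=U\Gamma_{u_0}U^\top,\qquad X=\Gamma_u-A,\qquad b=\|\Gamma_{u_0}\|=\|A\|.$$
By Duhamel's formula, $X$ is Hilbert–Schmidt and $\frac d{dt}\|X\|_{HS}^2=2\operatorname{Re}\langle X,\mathcal R\rangle_{HS}$.

Let $a_n$ and $x_n$ be the sums of the entries of $A$ and $X$ over $j+k+1=n$. Then $a_n+x_n=n\hat u(n)$. For an integer $M\ge2$, set
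$$Y=1+b^2+\|X\|_{HS}^2+\sum_{n=1}^M|\hat u(n)|^2.$$
Then $\|u\|_{BMO}^2\lesssim Y$ and $Y(0)\le1+2b^2$. The last identity in (7) produces a cancellation at low frequency:
$$Y'=-2\operatorname{Re}\sum_{n\le M}a_n\bar r_n+2\operatorname{Re}\sum_{n>M}x_n\bar r_n.$$

For dyadic $L$, Cauchy–Schwarz gives
$$\sum_{L\le n<2L}\frac{|a_n|^2}n\le\sum_{j,k<2L}|A_{jk}|^2\le2Lb^2.$$
Hence $\sum_{n\le M}|a_n/n|^2\lesssim b^2\log M$. Similarly $\sum_{n>M}|x_n/n|^2\le Y/M$. Finally, $\|(nr_n)\|_{\ell^2}\le\|u+u^2\|_2\lesssim Y$. We obtain
$$|Y'|\le C\big(b\sqrt{\log M}+\sqrt{Y/M}\big)Y.$$

Given $T$, take $M=\lceil\exp(C'(1+b)^2(1+T)^2)\rceil$ with $C'$ large. As long as $Y\le M$ and $|t|\le T$,
$$\log Y\le\log(1+2b^2)+CT\big(1+b\sqrt{\log M}\big)\le\tfrac12\log M.$$
By continuity, this holds on the part of $[-T,T]$ where $u$ exists. This proves (2) for Hölder solutions.

The bound $\|\Delta_ju\|_\infty\lesssim\min(\|u\|_{BMO},2^{-j\alpha}\|u\|_{C^\alpha})$ implies
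$$\|u\|_\infty\lesssim1+\|u\|_{BMO}\log(2+\|u\|_{C^\alpha}).$$
Also $\|F(u)\|_{C^\alpha}\lesssim(1+\|u\|_\infty)\|u\|_{C^\alpha}$. Gronwall's inequality for $\log(2+\|u\|_{C^\alpha})$ now bounds $\|u(t)\|_{C^\alpha}$ in terms of $t$ and $\|u_0\|_{C^\alpha}$. Part (b) follows from ODE theory, since $\mu_s(C^\alpha)=1$ for $0<\alpha<\min(s,1)$.

### 3.2. Data in BMO

Suppose $w_t=J(w+zw)+f$, with $z$ and $w$ real and bounded in $BMO$. Let $w^+$ be the positive-frequency part of $w$, and let $e=\sum_{n\ge1}(1+1/n)|\hat w(n)|^2\simeq\|w\|_2^2$. Since $\int(1+z)|w^+|^2$ is real,
$$e'=2\operatorname{Im}\int z\,\big(\overline{w^+}\big)^2+O(\|f\|_2\|w\|_2).$$
The integral has modulus at most $\|\Gamma_z\|\,\|w^+\|_2^2$. Therefore
$$\|w(t)\|_2\lesssim e^{C|t|\sup\|z\|_{BMO}}\big(\|w(0)\|_2+\|f\|_{L^1_tL^2_x}\big).\tag{8}$$
Taking $w=u-v$ and $z=u+v$ gives uniqueness and Lipschitz dependence.

The Fejér means of $u_0\in BMO$ are bounded in $BMO$ and converge in $L^2$. By (2) and (8), the corresponding solutions are locally bounded in $BMO$ and Cauchy in $C_tL^2$. By interpolation they converge in $C_tL^4$, so the limit solves (1). It inherits (2). This proves (a).

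### 3.3. Norm inflation

We use a rank-one solution of the model equation, of the kind studied in [Th]. Let $\rho=\rho_0e^{2\lambda t}$ and $p=(1-\rho)/(1+\rho)$, so that $p'=-\lambda(1-p^2)$. Define a real mean-zero function $V$ by
$$\hat V(n)=-i\lambda(1-p^2)p^{n-1},\qquad n\ge1.$$
Summing a geometric series gives
$$\widehat{V^2}(n)=\lambda^2(1-p^2)\big(2p^n-(n-1)(1-p^2)p^{n-2}\big)=i\,\partial_t\hat V(n).$$
The $n$-th coefficient of $V_t-F(V)$ is thus $i(n\hat V(n)-\widehat{V^2}(n))/(1+n)$. Consequently
$$\|V_t-F(V)\|_2\lesssim\|V\|_2+\|V\|_2^2.$$
For $\rho\le1/2$ and $0\le\sigma\le1/2$, we have $\|V\|_{H^\sigma}\simeq\lambda\rho^{1/2-\sigma}$.

Fix $0\le\sigma<1/2$ and $\varepsilon,T>0$. Set $\lambda=\varepsilon\rho_0^{\sigma-1/2}$ and let $\rho_0\to0$. Let $u$ solve (1) with $u(0)=V(0)$. Energy conservation gives $\|u\|_{H^{1/2}}\lesssim\lambda$. At time $T/\lambda$, (8) then yields
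$$\|u-V\|_2\lesssim_T\rho_0^{1/2}+\lambda\rho_0=o(\lambda\rho_0^{1/2}).$$
Interpolating with $\|u-V\|_{H^{1/2}}\lesssim\lambda$ gives $\|u-V\|_{H^\sigma}\to0$. For small $\rho_0$ we therefore have
$$\|u(0)\|_{H^\sigma}\simeq\varepsilon,\qquad\|u(T/\lambda)\|_{H^\sigma}\simeq\varepsilon e^{(1-2\sigma)T}.$$
Choosing $\varepsilon$ small, then $T$ large, then $\rho_0$ small proves (c). ∎

## 4. Singularity: proof of Theorem 3(b)

Fix $0<s\le1/2$ and $t\ne0$. Let $u_0$ have law $\mu_s$, and put
$$u(\tau)=\Phi_\tau u_0,\qquad\Theta(\tau,x)=\int_0^\tau\big(1+2u(r,x)\big)\,dr.$$
By Theorem 2(b), $u$ and $\Theta$ are almost surely bounded in every $C^\alpha$, $0<\alpha<s$, for $\tau$ between $0$ and $t$.

As in [CT], we separate the two measures by a high-frequency observable. Ours measures three-wave correlations, and we compute its limit exactly at time $t$.

Let $\chi$ be smooth, positive on $(1,4)$ and zero elsewhere. For $N=4^k$, let $P=P_N$ have symbol $\chi_n=\chi(n/N)$. For an integer $\nu\ge0$ to be chosen, define
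$$q_N(v)=N^{4s}|Pv|^2Pv,\qquad \mathcal O(v)=\lim_{L\to\infty}\frac1L\sum_{k=1}^L\int e^{-i\nu x}q_{4^k}(v)\,dx,$$
whenever the limit exists.

**Proposition 5.** There is $\kappa>0$ such that, almost surely, $\mathcal O(u_0)=0$ and $\mathcal O(u(t))=i\kappa\,c(u_0)$, where
$$c(u_0)=\int_{\mathbb T}e^{-i\nu x}\int_0^te^{-i(\Theta(t,x)-\Theta(\tau,x))}\,d\tau\,dx.$$

*Proof.* Let $M=2^m$ be the largest dyadic number not exceeding $N^{1-s/10}$. We may assume $4M<N$. Put $S=S_m$, $\ell=Su$, $h=u-\ell$ and $p=Pu$.

We write $O_*(B)$ for a quantity that is almost surely bounded by $C_{\omega,\varepsilon}N^\varepsilon B$ for every $\varepsilon>0$, uniformly in $N$, $x$ and $\tau$. Thus $p=O_*(N^{-s})$ and $h=O_*(M^{-s})$.

**Step 1: high frequencies rotate.** Let $\mathcal P$ be convolution with a kernel $\mathsf k$ of integral zero, and let $\delta_yv=v(\cdot-y)-v$. We use the identity, in the style of [CET],
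$$\mathcal P(vw)-v\,\mathcal Pw-w\,\mathcal Pv=\int \mathsf k(y)\,\delta_yv\,\delta_yw\,dy.\tag{9}$$
On positive frequencies, $J=-i+i(1+|D|)^{-1}$. Applying (9) to the positive-frequency part $\Delta_j^+$ of $\Delta_j$ gives
$$\partial_\tau\Delta_j^+u=-i(1+2u)\Delta_j^+u+O(2^{-2\alpha j}),\qquad\alpha<s.$$
The same argument applies to $P$. Integrate in time and sum over $j>m$. With $f=\sum_{j>m}\Delta_j^+u_0$ and $p_0=Pu_0=Pf$, we obtain
$$p=e^{-i\Theta}p_0+O_*(N^{-2s}),\qquad h=e^{-i\Theta}f+e^{i\Theta}\bar f+O_*(M^{-2s}).\tag{10}$$
The commutators $[P,e^{\pm2i\Theta}]$ have norm $O_*(N^{-s})$ on $L^\infty$, and $P(\bar f^2)=0$. Hence
$$P(h^2)=e^{-2i\Theta}P(f^2)+2P(|f|^2)+O_*(M^{-3s}).\tag{11}$$

**Step 2: the equation for $q_N$.** We have $P\ell=P(\ell^2)=0$ and $\partial_x\ell=O_*(M^{1-s})$. Applying (9) to $P(\ell h)$ gives
$$\partial_\tau p=-i(1+2\ell)p-iP(h^2)+O_*(M^{1-s}N^{-1-s}).$$
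Therefore $q=q_N(u(\tau))$ satisfies
$$\partial_\tau q=-i(1+2\ell)q+N^{4s}\big(ip^2\overline{P(h^2)}-2i|p|^2P(h^2)\big)+O_*\big((M/N)^{1-s}\big).$$
Substituting (10) and (11) costs a further error $O_*(N^{2s}M^{-3s})$. Both errors tend to zero uniformly, so
$$\partial_\tau q=-i(1+2\ell)q+Y_N+e^{-2i\Theta}\tilde Y_N+o(1),\tag{12}$$
where
$$Y_N=N^{4s}\big(ip_0^2\,\overline{P(f^2)}-4i|p_0|^2P(|f|^2)\big),$$
$$\tilde Y_N=2iN^{4s}\big(p_0^2\,\overline{P(|f|^2)}-|p_0|^2P(f^2)\big).$$

**Step 3: the source converges.** The law of $f$ is invariant under multiplication by unimodular constants, so $\mathbb E\tilde Y_N=0$. With $\sigma_n=n^{-2s-1}$, Wick's formula gives
$$\mathbb EY_N=2iN^{4s}\sum_{a,b\geq1}\chi_a\chi_b\chi_{a+b}\big(\sigma_a\sigma_b-\sigma_a\sigma_{a+b}-\sigma_b\sigma_{a+b}\big).$$
This Riemann sum converges to $i\kappa$, where
$$\kappa=2\iint\chi(a)\chi(b)\chi(a+b)\,\frac{(a+b)^{2s+1}-a^{2s+1}-b^{2s+1}}{\big(ab(a+b)\big)^{2s+1}}\,da\,db.$$
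Since $s>0$, we have $\kappa>0$.

A unit Cameron–Martin variation of $u_0$ changes $f$ by $O(M^{-s-1/2})$ in $L^2$. Also $\mathbb E\|f\|_6^6\lesssim M^{-6s}$, and $P$ is uniformly bounded on every Lebesgue space. By Hölder's inequality and the Gaussian Poincaré inequality, each Fourier coefficient of $Y_N$ or $\tilde Y_N$ has variance $O(N^{8s}M^{-8s-1})$. Both functions have spectrum in $[-12N,12N]$, so
$$\mathbb E\|Y_N-\mathbb EY_N\|_{H^{-s/2}}^2+\mathbb E\|\tilde Y_N\|_{H^{-s/2}}^2\lesssim(N/M)^{8s+1}N^{-s}\lesssim N^{-s/2}.$$
This is summable over $N=4^k$. Thus $Y_N\to i\kappa$ and $\tilde Y_N\to0$ in $H^{-s/2}$, almost surely.

Solve (12) with the integrating factor $e^{iS\Theta}$. The phase factors that appear are bounded in $C^\alpha\subset H^{s/2}$ for $s/2<\alpha<s$, and $S\Theta\to\Theta$ uniformly. Consequently, almost surely,
$$\int e^{-i\nu x}q_N(u(t))\,dx=I_N+i\kappa\,c(u_0)+o(1),\tag{13}$$
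where $I_N=\int e^{-i\nu x}e^{-iS\Theta(t)}q_N(u_0)\,dx$.

**Step 4: the initial term averages out.** For deterministic $\phi\in L^\infty$, the variable $\int\phi\,q_N(u_0)$ is odd in $u_0$, and so has mean zero. The Poincaré inequality gives
$$\mathbb E\Big|\int\phi\,q_N(u_0)\Big|^2\lesssim\|\phi\|_\infty^2N^{8s}N^{-2s-1}\,\mathbb E\|p_0\|_4^4\lesssim\|\phi\|_\infty^2N^{2s-1}.\tag{14}$$

Let $\Theta_N$ be the phase of the exact solution with initial value $\pi_Nu_0$. Define $I_N'$ by replacing $\Theta$ with $\Theta_N$ in $I_N$.

The function $q_N(u_0)$ depends only on the $g_n$ with $N<n<4N$, whereas $\Theta_N$ depends only on those with $n\le N$. So $(I'_{4^k})_k$ is a martingale difference sequence. It is bounded in $L^2$ by (14), because $s\le1/2$. By the martingale strong law, its Cesàro means tend to zero almost surely. The same argument without the phase proves $\mathcal O(u_0)=0$.

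It remains to show that $I_N-I_N'\to0$. For small $\beta>0$ we have $\|u_0-\pi_Nu_0\|_{C^\beta}=O_*(N^{\beta-s})$. Theorem 2(b) therefore gives $\Theta-\Theta_N=O_*(N^{-s})$. By Bernstein's inequality, the function
$$D=e^{-i\nu x}\big(e^{-iS\Theta(t)}-e^{-iS\Theta_N(t)}\big)$$
satisfies
$$\|D\|_2+M^{-1}\|\partial_xD\|_2=O_*(N^{-s}).\tag{15}$$
By (14), Markov's inequality and the Borel–Cantelli lemma,
$$\sum_n\frac{|\widehat{q_N(u_0)}(n)|^2}{1+n^2/M^2}=O_*(MN^{2s-1}).\tag{16}$$
Cauchy–Schwarz with (15) and (16) gives $I_N-I_N'=O_*((M/N)^{1/2})\to0$. Averaging (13) over $k$ finishes the proof. ∎

**Nonvanishing of the limit.** By Theorem 2(b), $c$ is real-analytic on $C^\alpha$ for $0<\alpha<s$. We first choose $\nu$ so that $c(\phi)\neq0$ for some trigonometric polynomial $\phi$.

If $t\notin2\pi\mathbb Z$, take $\nu=0$. Then $c(0)=\int_0^te^{-i(t-\tau)}d\tau\ne0$.

If $t\in2\pi\mathbb Z\setminus\{0\}$, take $\nu>|t|$ and put $\theta=\nu/(1+\nu)$. The solution with initial value $\varepsilon\cos\nu x$ is $\varepsilon\cos(\nu x-\theta\tau)+O(\varepsilon^2)$. Hence
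$$\frac d{d\varepsilon}c(\varepsilon\cos\nu x)\Big|_{\varepsilon=0}=-i\int_0^te^{i\tau}\int_\tau^te^{-i\theta r}\,dr\,d\tau=\frac{i\,(e^{it/(1+\nu)}-1)}{\theta(1-\theta)}\ne0.$$

Now let $L$ exceed the degree of $\phi$, and condition on $y_L=u_0-\pi_Lu_0$. If $c(\phi+y_L)\ne0$, then $v\mapsto c(v+y_L)$ is a nonzero analytic function on the range of $\pi_L$. Its zero set is then Lebesgue-null. It follows that
$$\mathbb P\big(c(u_0)=0\big)\le\mathbb P\big(c(\phi+y_L)=0\big).$$
The right side tends to zero as $L\to\infty$, because $y_L\to0$ in $C^\alpha$ almost surely.

By Proposition 5, the Borel set $\{\mathcal O=0\}$ has full measure for $\mu_s$ and measure zero for $(\Phi_t)_\#\mu_s$. ∎

## 5. The density: proof of Theorem 3(c)

Let $s>1/2$ and $\psi(n)=n|n|^{2s+1}/(1+|n|)$. The derivative of $\sum_{n=1}^Nn^{2s+1}|\hat u(n)|^2$ along $\Phi_t^N$ is
$$Q_N(u)=\frac i3\sum_{\substack{n_1+n_2+n_3=0\\0<|n_j|\le N}}\big(\psi(n_1)+\psi(n_2)+\psi(n_3)\big)\,\hat u(n_1)\hat u(n_2)\hat u(n_3).\tag{17}$$
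By Liouville's theorem, $(\Phi^N_t)_\#\mu_s=\rho_t^N\mu_s$, where
$$\rho^N_t=\exp\int_0^tQ_N\circ\Phi^N_{-\tau}\,d\tau.$$

When $|n_1|\ge|n_2|\ge|n_3|$, the multiplier in (17) is $O(|n_1|^{2s}|n_3|)$ by the mean value theorem. No two of the frequencies sum to zero, and
$$\sum_{1\le m\le n}n^{-2}m^{1-2s}<\infty.$$
Wick's formula thus shows, as in [GLT], that $Q_N$ converges in $L^2(\mu_s)$ to a limit $Q$.

Since $\sum_{|m|\le n}|m||\hat h(m)|\lesssim n\|h\|_{H^{1/2}}$, the same multiplier bound and Schur's test give
$$|Q_N(h)|\lesssim\|h\|_{H^{1/2}}\|h\|_{H^{s+1/2}}^2.\tag{18}$$

**Exponential moments.** The set $B_R=\{E\le R\}$ is invariant under $\Phi_t^N$ and $\Phi_t$. We give a short proof, valid for all $s>1/2$, of the exponential bound used in [GLT, F].

The polynomials $Q_N$ have degree three and are bounded in $L^2(\mu_s)$. By Hermite expansion, so are their Cameron–Martin derivatives. For a constant $C_2$ independent of $N$, the set
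$$A_N=\{y:\ |Q_N(y)|+\|\nabla Q_N(y)\|+\|\nabla^2Q_N(y)\|+\|y\|_{H^{1/2}}\le C_2\}$$
therefore has measure at least $1/2$.

By Gaussian isoperimetry, outside a set of measure $e^{-r^2/2}$ we can write $u=y+h$, with $y\in A_N$ and $h$ of Cameron–Martin norm at most $r$. If $u\in B_R$, then $\|h\|_{H^{1/2}}\le C_R$. Taylor's formula and (18) then give $|Q_N(u)|\le C_R(1+r^2)$. Hence, for some $t_R>0$,
$$\sup_N\int_{B_R}e^{4t_R|Q_N|}\,d\mu_s<\infty.$$

**Passage to the limit.** Put $m_N=\sup_{|t|\le t_R}\|\rho_t^N\|_{L^2(B_R,\mu_s)}$. This is finite, because $Q_N$ is bounded on $B_R$. Following Cruzeiro [Cr], Jensen's inequality gives, for $0<|t|\le t_R$,
$$\int_{B_R}(\rho^N_t)^2d\mu_s\le\frac1t\int_0^t\int_{B_R}e^{2tQ_N}\rho^N_{-\tau}\,d\mu_s\,d\tau\le m_N\Big(\int_{B_R}e^{4t_R|Q_N|}d\mu_s\Big)^{1/2}.$$
Thus $m=\sup_Nm_N<\infty$.

For $1/2<\sigma<s$, the fields $F_N$ are uniformly Lipschitz on bounded sets of $H^\sigma$, and converge to $F$ uniformly on compact sets. So $\Phi_t^Nu\to\Phi_tu$ in $H^\sigma$ for every $u\in H^\sigma$. By weak compactness, $(\Phi_t)_\#(1_{B_R}\mu_s)$ has a density of $L^2$ norm at most $m$ when $|t|\le t_R$.

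For $|\tau|\le t_R$, it follows that
$$\|Q_N\circ\Phi^N_\tau-Q\circ\Phi_\tau\|_{L^1(B_R)}\le m\|Q_N-Q_M\|_{L^2}+\|Q_M\circ\Phi_\tau^N-Q_M\circ\Phi_\tau\|_{L^1(B_R)}+m\|Q_M-Q\|_{L^2}.$$
For fixed $M$, the middle term tends to zero by bounded convergence. Letting $N\to\infty$ and then $M\to\infty$ shows that the left side tends to zero. It is also bounded uniformly in $\tau$.

Consequently, for $|t|\le t_R$,
$$\rho_t^N\longrightarrow\rho_t:=\exp\int_0^tQ\circ\Phi_{-\tau}\,d\tau$$
in measure on $B_R$. The $L^2$ bound upgrades this to convergence in $L^1(B_R)$. This proves the formula on $B_R$ for $|t|\le t_R$.

The identity $\rho_{t+t'}=\rho_t\cdot(\rho_{t'}\circ\Phi_{-t})$ and the invariance of $B_R$ extend the formula to all $t$. Since $\mu_s(\bigcup_RB_R)=1$, the proof is complete. ∎
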